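\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\Prop}{\mathbf{Prop}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Torsion in the Nil $K$-groups of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Bass Nil groups $NK_n(X)$ of an arbitrarily singular separated scheme $X$ of finite type over $\Z$, up to groups of finite exponent, in terms of Hochschild homology. For affine $X$, the Nil groups in degrees $\le n$ have finite exponent if and only if the generic fibre $X_\Q$ is $K_n$-regular. In general their torsion is unbounded. If the singular locus of $X_\Q$ has proper closure in $X$, then up to isogeny
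$$NK_n(X) \sim \bigoplus_{m \ge 1} \big( \Z^{a_n} \oplus (\Z/m)^{r_n} \big),$$
where $r_n$ is the rank of a periodicity operator attached to $X_\Q$. For isolated hypersurface singularities, all $r_n$ vanish exactly when the singularities are quasi-homogeneous. Resolution of singularities is used only in characteristic zero.
\end{abstract}

This paper is about the torsion in the groups
$$NK_n(X) := \ker \big(K_n(X \times \A^1) \to K_n(X)\big)$$
of an \emph{arithmetic scheme} $X$, by which we mean a separated scheme of finite type over $\Z$. Rationally, these groups are known. Put
\begin{align*}
W_j &:= \pi_j \fib\big(HH(X_\Q) \to L_{\mathrm{cdh}} HH(X_\Q)\big), \\
V_j &:= \pi_j \fib\big(HC(X_\Q) \to L_{\mathrm{cdh}} HC(X_\Q)\big).
\end{align*}
Here $HH$ and $HC$ are Hochschild and cyclic homology, and $L_{\mathrm{cdh}}$ is the cdh-sheafification. These $\Q$-vector spaces sit in Connes' exact sequence
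\begin{equation}\label{eq:connes}
\dots \to W_n \to V_n \xrightarrow{S} V_{n-2} \to W_{n-1} \to \dots,
\end{equation}
and by work of Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW1},
\begin{equation}\label{eq:rational}
NK_n(X) \otimes \Q = NK_n(X_\Q) \cong \bigoplus_{m \ge 1} W_{n-1}.
\end{equation}
Morrow has conjectured that $NK_n(X)$ is killed by a power of $p$ if $X[1/p]$ is regular \cite[Conjecture A.1]{CPT}. For arithmetic schemes, this concerns the case of a smooth generic fibre in the following problem.

\begin{question}\label{q:main}
What is $NK_n(X)$, up to groups of finite exponent, if $X_\Q$ is allowed to be singular? When does this group, or its torsion subgroup, have finite exponent?
\end{question}

A homomorphism is an \emph{isogeny} if its kernel and cokernel have finite exponent. We write $M \sim M'$ for isogenous groups. Our answer to the first part of the question is as follows.

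\begin{theorem}\label{thm:intro-main}
(see Theorem \ref{thm:main}) Let $X$ be any arithmetic scheme. Let $H$ be the Hochschild homology over $\Z$ of $X$ relative to a hyperresolution by schemes with smooth generic fibre (Definition \ref{def:resolution}). Then
$$NK_n(X) \sim \bigoplus_{m \ge 1} \pi_{n-1} (H_{hC_m}) \qquad \text{for all } n \in \Z.$$
Here the cyclic group $C_m$ acts through the circle.
\end{theorem}

The next two theorems concern the second part. Recall that a ring is \emph{$K_n$-regular} if its iterated Nil groups $N^sK_n$ vanish for all $s \ge 1$.

\begin{theorem}\label{thm:intro-exponent}
(see Theorem \ref{thm:exponent}) Let $R$ be a finitely generated commutative ring. Then $R \otimes \Q$ is $K_n$-regular if and only if a single positive integer kills all the groups $N^sK_j(R)$ with $s \ge 1$ and $j \le n$.
\end{theorem}

\begin{theorem}\label{thm:intro-torsion}
(see Theorems \ref{thm:proper}, \ref{thm:hypersurface}) Let $X$ be an arithmetic scheme over $\Lambda = \Z[1/N]$. Assume that the closure in $X$ of the singular locus of $X_\Q$ is proper over $\Lambda$. Then
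$$NK_n(X) \sim \bigoplus_{m \ge 1} \big( \Lambda^{a_n} \oplus (\Lambda/m)^{r_n} \big),$$
where $a_n = \dim W_{n-1}$ and $r_n = \rk(S: V_n \to V_{n-2})$.

Suppose moreover that $X_\Q$ has pure dimension $d \ge 1$ and only isolated hypersurface singularities. Then the torsion subgroup of $NK_n(X)$ has finite exponent for every $n$ if and only if all these singularities are quasi-homogeneous.
\end{theorem}

The properness assumption holds if $X$ is proper over $\Lambda$. If $X_\Q$ has isolated singularities, it holds after inverting finitely many primes. The following example shows that a Nil group can be torsion without having finite exponent, already in degree $0$.

\begin{corollary}\label{cor:example}
Let $R = \Z[x,y,z]/(z^2+y^3+x^{10}+x^7y)$. Then
$$NK_0(R) \sim \bigoplus_{m \ge 1} (\Z/m)^r \qquad \text{for some } r \ge 1.$$
In particular, $NK_0(R)$ is a torsion group whose $p$-primary part has infinite exponent for every prime $p$.
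\end{corollary}

\begin{proof}
Let $f$ be the defining polynomial. We have $3xf_x+10yf_y+15zf_z-30f = x^7y$ and $f_y = 3y^2+x^7$. Hence the origin is the only singular point of $R_\Q$, and Theorem \ref{thm:intro-torsion} applies with $\Lambda = \Z$.

By \cite{CHWW2}, $NK_0(R_\Q) = 0$ and $N^2K_0(R_\Q) \ne 0$. The facts (K2) and (K3) recalled in Section \ref{sec:K} give $NK_{-1}(R_\Q) \neq 0$ and $NK_j(R_\Q) = 0$ for $j \le -2$. By \eqref{eq:rational}, we get $W_{-1} = 0$, $W_{-2} \ne 0$, and $W_j = 0$ for $j < -2$. Therefore $V_{-2} = W_{-2} \neq 0$, and $S: V_0 \to V_{-2}$ is surjective by \eqref{eq:connes}. Thus $a_0 = 0$ and $r_0 \ge 1$.
\end{proof}

The closest earlier work is that of Chinburg, Pappas and Taylor \cite{CPT}, who show that the Nil groups of integral group rings of finite groups have finite exponent. In the appendix to that paper, Morrow proves his conjecture for excellent schemes admitting a suitable resolution of singularities. The first step towards Theorem \ref{thm:intro-main} is to remove this hypothesis for arithmetic schemes (Proposition \ref{prop:smooth}). The main point of the present paper is the passage to singular generic fibres. There, the Nil groups of the thickenings that occur in pro-descent are not even torsion, so they have to be computed rather than bounded.

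Finite exponents for relative $K$-groups of nilpotent ideals in finite characteristic are due to Geisser and Hesselholt \cite{GH}; see also \cite{LT}. The idea of comparing relative $K$-theory with cyclic homology up to isogeny appears, one prime at a time, in the work of Beilinson \cite{Be} and of Antieau, Mathew, Morrow and Nikolaus \cite{AMMN}. We need such a comparison for all primes at once. We obtain it by applying Goodwillie's rational theorem to an infinite product of matrix rings (Section \ref{sec:trace}). The descent argument then follows the characteristic zero pattern of \cite{CHSW, CHWW1}. The use of flattening to kill $K$-theory classes goes back to Kerz and Strunk \cite{KS}. Alterations and transfers were used as a substitute for resolution by Kelly \cite{Ke}.

Our method has three limitations. It gives no explicit exponents. It uses the coherence of Hochschild homology over $\Z$, so we do not treat more general Noetherian schemes. Finally, without the properness assumption of Theorem \ref{thm:intro-torsion} we have no numerical criterion for the torsion subgroup to have finite exponent.

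\section{Preliminaries}

\subsection{Isogenies}

An abelian group is \emph{bounded} if it has finite exponent. A spectrum is bounded if each of its homotopy groups is. This is unrelated to the term ``bounded below'', which refers to homological degrees. If the kernel and cokernel of a homomorphism $f$ are killed by $c$, there is a homomorphism $g$ with $fg = c^2$ and $gf = c^2$. Thus isogenies are the maps that become invertible when the $\mathrm{Hom}$-groups of abelian groups are tensored with $\Q$. The resulting \emph{isogeny category} is the Serre quotient by the bounded groups.

For a set $I$ and an abelian group or spectrum $M$, put
$$\Pi_I M := \Big(\prod_I M\Big) \otimes \Q.$$
This is exact in $M$ and contravariant in $I$, and $\pi_n \Pi_I M = \Pi_I \pi_n M$. Let $\T$ be the circle group. If $M$ is a bounded below spectrum with $\T$-action, then $(\Pi_I M)_{h\T} = \Pi_I (M_{h\T})$, because $B\T$ has finite skeleta.

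\begin{lemma}\label{lem:isogeny}
Let $M$ and $M'$ be abelian groups.
\begin{enumerate}[(i)]
\item $M$ is bounded if and only if $\Pi_I M = 0$ for all $I$.
\item If there are isomorphisms $\varphi_I: \Pi_I M \to \Pi_I M'$, natural in $I$, then $M \sim M'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The element $\mathrm{id}_M \in \prod_M M$ is torsion if and only if $M$ is bounded.

(ii): Write $\varphi_M(\mathrm{id}_M) = f/c$ for a map of sets $f: M \to M'$ and an integer $c \ge 1$. By naturality, $\varphi_I(a) = (f \circ a)/c$ for every map $a: I \to M$. Apply this to the two projections $M \times M \to M$ and to their sum. Since $\varphi_{M \times M}$ is additive, there is an integer $c' \ge 1$ such that $c'(f(x+y)-f(x)-f(y)) = 0$ for all $x$ and $y$. So $c'f$ is a homomorphism, and $\Pi_I(c'f) = cc'\varphi_I$ is bijective for all $I$. By (i), $c'f$ is an isogeny.
\end{proof}

\subsection{$K$-theory and Hochschild homology}\label{sec:K}

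We write $K$ for nonconnective $K$-theory and $KH$ for homotopy $K$-theory. Derived Hochschild homology over $\Z$, extended to schemes by Zariski descent, is denoted $HH$, and $HC := HH_{h\T}$. For a functor $E$ we put $NE(X) := \fib(E(X \times \A^1) \to E(X))$.

A \emph{blow-up square} is a cartesian square
\begin{equation}\label{eq:square}
\begin{array}{ccc} Z' & \longrightarrow & Y' \\ \downarrow & & \downarrow \\ Z & \longrightarrow & Y \end{array}
\end{equation}
of arithmetic schemes such that $Z \to Y$ is a closed immersion and $Y' \to Y$ is proper and an isomorphism over $Y \setminus Z$. A contravariant functor \emph{satisfies descent} if it takes these squares to cartesian squares. For example, $KH$ does \cite{Ci}.

We use the following known results.

\begin{enumerate}[(K1)]
\item $NK$ vanishes on regular Noetherian schemes. For any multiplicative set $\Sigma$ of positive integers, $\Sigma^{-1} NK_n(X) = NK_n(X \otimes \Sigma^{-1}\Z)$ \cite{We}, \cite[\S 9]{TT}.

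\item For Noetherian $X$, we have $K_j(X) = 0$ for $j < -\dim X$, and $N^sK_j(X) = 0$ for $s \ge 1$ and $j \le -\dim X$ \cite[Theorem B]{KST}.

\item A $K_n$-regular ring is $K_{n-1}$-regular \cite{Vo}. For any ring $R$ and $s \geq 1$, the group $N^sK_n(R)$ is a direct summand of a direct sum of copies of the groups $NK_{n-i}(R)$, $0 \le i < s$. This follows by comparing the formulas of Bass and of Quinn for $K_n(R[\Z^s])$; see \cite{Da}.

\item Let $J$ be a nilpotent ideal in an associative ring $B$. The trace and the norm map
$$K(B,J)_\Q \longrightarrow (THH(B,J)_\Q)^{h\T} \longleftarrow (THH(B,J)_\Q)_{h\T}[1]$$
are equivalences \cite{Go1, Go2}; see also \cite[Chapter 7]{DGM}.

\item For a $B$-bimodule $M$, let $\widetilde K(B;M) := \fib(K(B \oplus M) \to K(B))$, where $B \oplus M$ is the trivial square-zero extension. Extend this to simplicial bimodules by geometric realization. Let $M[S^k] := M \otimes \widetilde\Z[S^k]$, where $S^k = \Delta^k/\partial\Delta^k$. There are isomorphisms, natural in $(B,M)$,
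$$\pi_j THH(B;M) \cong \pi_{j+k+1} \widetilde K(B; M[S^k]) \qquad (k \ge k(j)),$$
where $k(j)$ does not depend on $B$ and $M$. This is the theorem of Dundas and McCarthy \cite{DM}, together with the usual connectivity estimate for the stabilization maps \cite{DGM}.

\item Given a blow-up square, let $Q_r$ be the square in which $Z$ and $Z'$ are replaced by their $r$-th infinitesimal neighbourhoods. Let $E(Q_r)$ be the total fibre of $E$ on this square. For $E = K$, $HH$, $HC$ and every $n$, the tower $(\pi_n E(Q_r))_r$ is pro-zero \cite[Theorem A]{KST}, \cite{Mo1}.

\item On smooth $\Q$-schemes, $HH$ and $HC$ agree with their cdh-sheafifications. In particular, they take blow-ups in smooth centres to cartesian squares \cite{CHSW, CHW}.
\end{enumerate}

The grading of $\Z[t]$ gives a $\T$-equivariant decomposition
$$HH(\Z[t]) = \Z \oplus \bigoplus_{m \ge 1} \Z \otimes (\T/C_m)_+.$$
By the K\"unneth formula we obtain, naturally in $X$,
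\begin{equation}\label{eq:weights}
NHH(X) = \bigoplus_{m \ge 1} HH(X) \otimes (\T/C_m)_+, \qquad NHC(X) = \bigoplus_{m \ge 1} HH(X)_{hC_m}.
\end{equation}

Let $H$ be a complex of abelian groups with $\T$-action. The character $z \mapsto z^m$ has unit sphere $\T/C_m$, and its Euler class is $m$ times the generator of $H^2(B\T, \Z)$. The Gysin sequence therefore reads
\begin{equation}\label{eq:gysin}
H_{hC_m} \longrightarrow H_{h\T} \xrightarrow{\ mS\ } H_{h\T}[2].
\end{equation}

\begin{lemma}\label{lem:orbits}
If $H$ is bounded below and $\pi_j H$ is a bounded group for all $j \le n$, then so is $\bigoplus_m \pi_j(H_{hC_m})$ for all $j \le n$.
\end{lemma}

\begin{proof}
By the homotopy orbit spectral sequence, $\pi_j(H_{hC_m})$ is killed by the product of the exponents of the groups $\pi_i H$, $i \le j$. This integer does not depend on $m$.
\end{proof}

\subsection{Hyperresolutions}

An arithmetic scheme is \emph{generically smooth} if its generic fibre is smooth over $\Q$. The generic fibre may be empty, and we put $\dim \emptyset = -1$.

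Let $\Prop_X$ be the category of proper schemes over an arithmetic scheme $X$. Let $\cP_X$ be the smallest stable $\infty$-category of presheaves of spectra on $\Prop_X$ that contains the representable presheaves $[Y]$. Any contravariant functor from $\Prop_X$ to a stable $\infty$-category extends uniquely to an exact contravariant functor on $\cP_X$.

We call $D \in \cP_X$ \emph{acyclic} if $E(D) = 0$ for every spectrum-valued functor $E$ that satisfies descent. The total cofibre of a blow-up square is acyclic. Base change along any map $X' \to X$ preserves blow-up squares, hence acyclic objects.

\begin{definition}\label{def:resolution}
A \emph{hyperresolution} of $X$ is a cofibre sequence $G \to [X] \to D$ in $\cP_X$ such that $D$ is acyclic and $G$ is obtained by finite colimits from objects $[Y]$ with $Y$ generically smooth. The Hochschild homology of $X$ relative to $G$ is
$$HH(D) = \fib\big(HH(X) \to HH(G)\big).$$
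\end{definition}

The next proof adapts the construction of \cite[Expos\'e I]{GNPP} to schemes over $\Z$.

\begin{lemma}\label{lem:resolution}
Every arithmetic scheme $X$ has a hyperresolution. One may assume that $\dim Y_\Q \le \dim X_\Q$ for all $Y$ occurring in $G$.
\end{lemma}

\begin{proof}
We show more generally that for a diagram $Y_\bullet: P \to \Prop_X$ indexed by a finite poset, there is a map of diagrams $G_\bullet \to [Y_\bullet]$ with acyclic cofibres such that each $G_i$ is obtained by finite colimits from generically smooth schemes whose generic fibres have dimension at most $d := \max_i \dim Y_{i,\Q}$.

We use induction on $d$. If $d = -1$, take $G_\bullet = [Y_\bullet]$. Let $d \ge 0$. The cofibre of $[Y_{i, \mathrm{red}}] \to [Y_i]$ is acyclic, so we may assume that all $Y_i$ are reduced.

Let $\Sigma_i \subset Y_i$ consist of the images of the generic points of the $d$-dimensional components of $Y_{j,\Q}$, for all $j \le i$. The pairs $\sigma = (i,x)$ with $x \in \Sigma_i$ form a finite poset, in which $(j,y) \le (i,x)$ means that $j \le i$ and $y$ maps to $x$. Let $\Gamma_\sigma \subset Y_i$ be the closure of $x$.

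By descending induction on $\sigma$ we construct proper birational maps $\Gamma'_\sigma \to \Gamma_\sigma$ with $\Gamma'_\sigma$ integral and generically smooth. Take the closure of $\Spec k(x)$ in the product, over $X$, of $\Gamma_\sigma$ and all $\Gamma'_\tau$ with $\tau > \sigma$. By Hironaka's theorem, its generic fibre is resolved by a sequence of blow-ups. Blowing up the closures of the centres gives $\Gamma'_\sigma$. The resulting maps $\Gamma'_\sigma \to \Gamma'_\tau$ are compatible with composition, since this can be checked at generic points.

We get a diagram $Y'_i := \coprod_{x \in \Sigma_i} \Gamma'_{(i,x)}$ mapping to $Y_\bullet$. The map $Y'_i \to Y_i$ is an isomorphism outside a closed subset $Z^0_i$ whose generic fibre has dimension $<d$. Let $Z_i$ be the union of the images of the $Z_j^0$, $j \le i$, with its reduced structure, and let $Z'_i$ be its preimage in $Y'_i$. This is a diagram of blow-up squares, and the generic fibres of $Z_i$ and $Z_i'$ have dimension $<d$.

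Apply the induction hypothesis to the diagram $Z'_\bullet \to Z_\bullet$, indexed by $P \times \{0<1\}$, and call the result $G'_\bullet \to G''_\bullet$. Both maps in
$$G_\bullet := [Y'_\bullet] \sqcup_{G'_\bullet} G''_\bullet \longrightarrow [Y'_\bullet] \sqcup_{[Z'_\bullet]} [Z_\bullet] \longrightarrow [Y_\bullet]$$
have acyclic cofibres, so $G_\bullet$ is as required.
\end{proof}

Consider the fibre of $HH((-)_\Q) \to L_{\mathrm{cdh}}HH((-)_\Q)$. By (K7), it vanishes on $G$, so its values on $X$ and on $D$ agree. The target of the map vanishes on $D$. The same holds for $HC$. Hence, for any hyperresolution,
\begin{equation}\label{eq:generic}
\pi_j HH(D) \otimes \Q = W_j, \qquad \pi_j HC(D) \otimes \Q = V_j.
\end{equation}

\begin{lemma}\label{lem:coherent}
For any $D \in \cP_X$ there is a bounded below complex $\cH(D)$ of $\mathcal O_X$-modules with coherent homology sheaves such that $R\Gamma(U, \cH(D)) = HH(D|_U)$ for all open subschemes $U \subset X$.
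\end{lemma}

\begin{proof}
The Hochschild homology groups of a finitely generated commutative ring are finitely generated modules, and their formation commutes with localization. For $f: Y \to X$ proper, let $\cH(Y)$ be the derived direct image of the Hochschild homology sheaf of $Y$. It is functorial in $Y$ and bounded below, and its homology is coherent because $f$ is proper. These properties are stable under shifts and cones.
\end{proof}

\section{The trace map up to isogeny}\label{sec:trace}

\subsection{Infinite products of matrix rings}

For a ring $A$, let $M(A) := \bigcup_k M_k(A)$ be the nonunital ring of finite matrices. For a set $I$, let
$$A_I := \Z \oplus \prod_I M(A)$$
be the ring obtained by adjoining a unit to the product. Let $E$ be connective $K$-theory or $THH$, and put $\overline E(A_I) := \fib(E(A_I) \to E(\Z))$. If $I$ is a point, Morita invariance identifies $\overline E(A_I)$ with $E(A)$, compatibly with the trace map and the $\T$-action. The projections of $A_I$ therefore induce a map
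$$\theta: \overline E(A_I) \longrightarrow \prod_I E(A).$$

The following lemma says that $K$ and $THH$ commute with products of additive categories. For $K$-theory this is due to Carlsson \cite{Ca}. For $THH$ see also \cite{CF}; we include a proof.

\begin{lemma}\label{lem:product}
The map $\theta$ is an equivalence in both cases.
\end{lemma}

\begin{proof}
The ring $A_I$ is the filtered colimit of the rings $\Z \times A_\nu$, where $\nu$ runs over the maps $I \to \Z_{\ge 1}$ and $A_\nu := \prod_i M_{\nu(i)}(A)$. Let $\mathbf P(A)$ be the category of finitely generated projective $A$-modules. Then $\mathbf P(A_\nu)$ is the full subcategory of $\prod_I \mathbf P(A)$ consisting of the direct summands of finite sums of copies of $(A^{\nu(i)})_i$. These subcategories exhaust the product. Hence $\overline K(A_I) = K(\prod_I \mathbf P(A))$. Connective $K$-theory commutes with arbitrary products of exact categories \cite[Theorem 4.1]{KW}. This proves the first case.

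The same description of $A_I$ as a colimit shows that
$$\overline{THH}(A_I) = THH(A_I; M), \qquad \text{where } M := \prod_I M(A).$$
Each term of the simplicial bimodule $M[S^k]$ is a finite sum $M^r$, and $A_I \oplus M^r = (A \oplus A^r)_I$. Apply the first case to $A$ and to $A \oplus A^r$. It shows that the projections induce an equivalence
$$\widetilde K(A_I; M^r) \longrightarrow \prod_I \widetilde K(A_{\mathrm{pt}}; M(A)^r).$$
Geometric realizations of connective spectra commute with products, since each homotopy group only depends on a finite skeleton. So we may replace $M^r$ and $M(A)^r$ by $M[S^k]$ and $M(A)[S^k]$. The second case now follows from (K5).
\end{proof}

\subsection{Descent}

The trace map $K \to THH \to HH$ is $\T$-equivariant for the trivial action on $K$. Together with the norm, it gives maps of functors on arithmetic schemes, natural in $I$,
\begin{equation}\label{eq:zigzag}
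\Pi_I K \longrightarrow (\Pi_I HH)^{h\T} \longleftarrow (\Pi_I HH)_{h\T}[1] = \Pi_I HC[1].
\end{equation}
Note that the homotopy fixed points are taken after applying $\Pi_I$. Let $T_I$ be the fibre of the left map and $P_I$ the cofibre of the right map.

\begin{lemma}\label{lem:nil}
The functors $T_I$ and $P_I$ are invariant under nilpotent thickenings.
\end{lemma}

\begin{proof}
Both functors have Zariski Mayer--Vietoris sequences. So it suffices to treat a ring $A$ with a nilpotent ideal $J$.

We have $HH(A) = THH(A) \otimes_{THH(\Z)} \Z$, and the groups $\pi_k THH(\Z)$ are finite for $k > 0$. The Postnikov filtration of $THH(\Z)$ shows that the fibre of $THH(A) \to HH(A)$ is bounded. Thus we may replace $\Pi_I HH$ by $\Pi_I THH$.

The map $A_I \to (A/J)_I$ is surjective, and its kernel $J_I := \prod_I M(J)$ is nilpotent. Connective and nonconnective relative $K$-theory agree for nilpotent ideals. Lemma \ref{lem:product} therefore gives equivalences
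$$K(A_I, J_I)_\Q = \Pi_I K(A,J), \qquad THH(A_I, J_I)_\Q = \Pi_I THH(A,J).$$
They are induced by ring homomorphisms, so they respect the trace and the $\T$-action. The claim is now (K4), applied to the pair $(A_I, J_I)$.
\end{proof}

The passage from pro-descent and nil-invariance to descent in the next proof follows Morrow \cite{Mo2}.

\begin{proposition}\label{prop:descent}
The functors $T_I$ and $P_I$ satisfy descent. Consequently, for any acyclic object $D \in \cP_X$ and any $n$,
$$\pi_n K(D) \sim \pi_{n-1} HC(D), \qquad \pi_n NK(D) \sim \bigoplus_{m \ge 1} \pi_{n-1}\big(HH(D)_{hC_m}\big).$$
\end{proposition}

\begin{proof}
We use the notation of (K6). The functor $\Pi_I$ preserves pro-zero towers of groups. Hence $\lim_r E(Q_r) = 0$ for $E = \Pi_I K$, $\Pi_I HH$ and $\Pi_I HC$. Limits commute with homotopy fixed points, so the same holds for $E = (\Pi_I HH)^{h\T}$. It then also holds for $E = T_I$ and $E = P_I$. In these two cases the tower is constant by Lemma \ref{lem:nil}, so its terms vanish. This proves the first claim.

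The product of a blow-up square with $\A^1$ is again one, so $NT_I$ and $NP_I$ satisfy descent as well. All four functors vanish on $D$. By \eqref{eq:zigzag}, we get isomorphisms, natural in $I$,
$$\Pi_I \pi_n K(D) \cong \Pi_I \pi_{n-1} HC(D), \qquad \Pi_I \pi_n NK(D) \cong \Pi_I \pi_{n-1} NHC(D).$$
We conclude by Lemma \ref{lem:isogeny} and \eqref{eq:weights}.
\end{proof}

\section{Nil groups of arithmetic schemes}

\subsection{Smooth generic fibres}

We call a blow-up square \eqref{eq:square} \emph{good} if $Y_\Q$ and $Z_\Q$ are smooth and $Y'_\Q$ is the blow-up of $Y_\Q$ in $Z_\Q$. The centre $Z_\Q$ may be empty, and it may contain components of $Y_\Q$. All four schemes in a good square are generically smooth.

\begin{lemma}\label{lem:good}
The total fibre of $NK$ on a good square is bounded.
\end{lemma}

\begin{proof}
Let $D \in \cP_Y$ be the total cofibre of the square. By (K7), the homology sheaves of $\cH(D)$ vanish on $Y_\Q$. They are coherent, so each of them is killed by a positive integer. Since $Y$ has finite cohomological dimension, $HH(D)$ is bounded. Now apply Proposition \ref{prop:descent} and Lemma \ref{lem:orbits}.
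\end{proof}

\begin{proposition}\label{prop:smooth}
If $X$ is generically smooth, then $NK(X)$ and the fibre of $K(X) \to KH(X)$ are bounded.
\end{proposition}

\begin{proof}
We prove the first claim by induction on $\delta(X) := (\dim X_\Q, \dim X)$, ordered lexicographically.

The square with $Z = X_{\mathrm{red}}$ and $Y' = \emptyset$ is good, so we may assume $X$ is reduced. Suppose $X = X_1 \cup X_2$, where $X_1$ is an irreducible component and $X_2$ is the union of the others. The square with $Y' = X_1$ and $Z = X_2$ is good, and $\delta(X_1 \cap X_2) < \delta(X)$. By Lemma \ref{lem:good} and induction on the number of components, we may assume $X$ is integral.

By de Jong's theorem, there is a proper, surjective, generically finite map $Y \to X$ with $Y$ regular \cite[Theorems 4.1, 8.2]{dJ}. By \cite[I.5.2.2]{RG}, there is a nonzero ideal $\mathfrak a \subset \mathcal O_X$ such that the strict transform of $Y$ is flat over the blow-up $\mathrm{Bl}_{\mathfrak a} X$. It is then finite and locally free, of some degree $e \ge 1$.

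We next construct a map $\widetilde X \to X$ that factors through $\mathrm{Bl}_{\mathfrak a} X$. If $X_\Q$ is empty, let $\widetilde X := \mathrm{Bl}_{\mathfrak a} X$. Otherwise, Hironaka's principalization theorem gives a sequence of blow-ups of $X_\Q$ in smooth, nowhere dense centres after which $\mathfrak a$ is invertible. Successively blow up the closures of these centres, and finally blow up the inverse image of $\mathfrak a$. The last step does not change the generic fibre. Call the result $\widetilde X$.

In both cases, each step is the map $Y' \to Y$ of a good square in which $\delta(Z)$ and $\delta(Z')$ are smaller than $\delta(X)$. By Lemma \ref{lem:good} and the induction hypothesis,
$$u: NK_n(X) \to NK_n(\widetilde X)$$
is an isogeny.

It remains to bound the image of $u$. Pulling back the strict transform of $Y$, we get a finite locally free map $g: \widetilde Y \to \widetilde X$ of degree $e$ such that $\widetilde Y \to X$ factors through $Y$. Since $NK_n(Y) = 0$, we have $g^* u = 0$. By the projection formula, the class $\alpha := [g_* \mathcal O_{\widetilde Y}] \in K_0(\widetilde X)$ kills the image of $u$. The element $\alpha - e$ vanishes on the members of a finite open cover, so it is nilpotent. Hence some power of $e$ is a multiple of $\alpha$, and this power kills the image of $u$. This proves the first claim.

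For $s \ge 1$, the group $N^sK_j(X)$ is a direct summand of $NK_j(X \times \A^{s-1})$, so it is bounded. By (K2), the spectral sequence $N^sK_j(X) \Rightarrow KH_{s+j}(X)$ has finitely many nonzero terms in each total degree. The second claim follows.
\end{proof}

If $X[1/p]$ is regular, then $NK_n(X)$ is $p$-primary by (K1), hence killed by a power of $p$. This is Morrow's prediction in the case of arithmetic schemes.

\subsection{Arbitrary generic fibres}

\begin{theorem}\label{thm:main}
Let $X$ be an arithmetic scheme and $G \to [X] \to D$ a hyperresolution. Put $H := HH(D)$ and $L_j := \pi_j HC(D)$. For every $n \in \Z$,
$$NK_n(X) \sim \bigoplus_{m \ge 1} \pi_{n-1}(H_{hC_m}), \qquad \pi_n \fib\big(K(X) \to KH(X)\big) \sim L_{n-1}.$$
The summands on the left sit in exact sequences
\begin{equation}\label{eq:summand}
0 \to L_{n-2}/mS(L_n) \to \pi_{n-1}(H_{hC_m}) \to \ker\big(mS: L_{n-1} \to L_{n-3}\big) \to 0.
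\end{equation}
\end{theorem}

\begin{proof}
Let $F := \fib(K \to KH)$. By Proposition \ref{prop:smooth}, the spectra $NK(G)$ and $F(G)$ are bounded. So the maps $NK(D) \to NK(X)$ and $F(D) \to F(X)$ induce isogenies on homotopy groups. Moreover $F(D) = K(D)$, because $KH$ satisfies descent. Both isogenies now follow from Proposition \ref{prop:descent}. The sequence \eqref{eq:summand} comes from \eqref{eq:gysin}.
\end{proof}

\section{Which Nil groups have finite exponent?}

\begin{theorem}\label{thm:exponent}
Let $R$ be a finitely generated commutative ring and $n \in \Z$. The following are equivalent:
\begin{enumerate}[(i)]
\item $R \otimes \Q$ is $K_n$-regular.
\item $NK_j(R)$ is a torsion group for all $j \le n$.
\item There is an integer $c \ge 1$ that kills $N^sK_j(R)$ for all $s \ge 1$ and $j \le n$.
\item $R[1/c]$ is $K_n$-regular for some integer $c \ge 1$.
\end{enumerate}
\end{theorem}

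\begin{proof}
The implications (iii) $\Rightarrow$ (iv) $\Rightarrow$ (i) follow from (K1). The implication (i) $\Rightarrow$ (ii) follows from (K1) and (K3).

Assume (ii), and apply Theorem \ref{thm:main} to $X = \Spec R$. The summand with $m=1$ shows that $\pi_j H$ is torsion for $j \le n-1$. By Lemma \ref{lem:coherent}, $\pi_j H$ is a finitely generated $R$-module, so it is bounded. By Lemma \ref{lem:orbits} and Theorem \ref{thm:main}, $NK_j(R)$ is bounded for all $j \le n$. Only finitely many of these groups are nonzero by (K2), so one integer $c$ kills all of them. By (K3), $c$ also kills $N^sK_j(R)$ for all $s \ge 1$ and $j \le n$.
\end{proof}

By Corollary \ref{cor:example}, it is not enough to assume (ii) for $j = n$ only.

\section{Is the torsion bounded?}

Throughout this section, $X$ is an arithmetic scheme over $\Lambda = \Z[1/N]$ such that the closure $X^{\mathrm s} \subset X$ of the singular locus of $X_\Q$ is proper over $\Lambda$. We put
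$$a_n := \dim W_{n-1}, \qquad r_n := \rk (S: V_n \to V_{n-2}).$$

\subsection{Relation to the periodicity operator}

\begin{theorem}\label{thm:proper}
The numbers $a_n$ and $r_n$ are finite, and
$$NK_n(X) \sim \bigoplus_{m \ge 1} \big( \Lambda^{a_n} \oplus (\Lambda/m)^{r_n} \big).$$
If $r_n = 0$, the torsion subgroup of $NK_n(X)$ has finite exponent. If $r_n > 0$, its $p$-primary part has infinite exponent for every prime $p \nmid N$.
\end{theorem}

\begin{proof}
We use the notation of Theorem \ref{thm:main}. Let $\mathcal S$ be the class of $\Lambda$-modules $M$ such that $cM$ is finitely generated for some $c \ge 1$. It is closed under subquotients and extensions. Each $M \in \mathcal S$ is isogenous to a free $\Lambda$-module of finite rank. In the isogeny category, maps between objects of $\mathcal S$ are the same as linear maps between their rationalizations.

The hyperresolution of $X$ restricts to a hyperresolution of any open subscheme. By \eqref{eq:generic} and (K7), $\cH(D)$ vanishes on the smooth locus of $X_\Q$. The $\Z$-torsion subsheaf of a homology sheaf of $\cH(D)$ is coherent, hence killed by a positive integer. The quotient by this subsheaf is coherent and supported on $X^{\mathrm s}$, so its cohomology groups are finitely generated over $\Lambda$. It follows that all $\pi_j H$ lie in $\mathcal S$. Since $H$ is bounded below, so do all $L_j$.

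Let $v_j := \dim V_j$. In the isogeny category, $S: L_n \to L_{n-2}$ is isomorphic to the map $\Lambda^{v_n} \to \Lambda^{v_{n-2}}$ that is the identity on $r_n$ coordinates and zero on the others. We use this one isomorphism for all $m$ simultaneously. It gives
\begin{align*}
\bigoplus_m L_{n-2}/mS(L_n) &\sim \bigoplus_m \big( \Lambda^{v_{n-2}-r_n} \oplus (\Lambda/m)^{r_n} \big), \\
\bigoplus_m \ker(mS: L_{n-1} \to L_{n-3}) &\sim \bigoplus_m \Lambda^{v_{n-1}-r_{n-1}}.
\end{align*}
The last module is free. Hence the direct sum of the sequences \eqref{eq:summand}, which is a sequence of $\Lambda$-modules, splits up to isogeny. By \eqref{eq:connes}, $a_n = (v_{n-2}-r_n) + (v_{n-1}-r_{n-1})$. This proves the formula. The last two statements follow because an isogeny restricts to an isogeny of torsion subgroups.
\end{proof}

\subsection{Relation to quasi-homogeneous singularities}

Let $d \ge 1$ and let $\widehat{\mathcal O} = \overline\Q[[x_0, \dots, x_d]]/(f)$ be an isolated hypersurface singularity. Its Milnor number $\mu$ is the colength of the ideal of partial derivatives of $f$ in the power series ring. Its Tjurina number $\tau$ is the colength of the ideal generated by $f$ and these derivatives. Let $\widehat\Omega^*$ be the complex of continuous K\"ahler forms of $\widehat{\mathcal O}$. We need two classical facts. They are usually stated for complex analytic germs, and carry over to our setting by completion and finite determinacy.

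\begin{enumerate}[(a)]
\item The space $\widehat\Omega^d/d\widehat\Omega^{d-1}$ has dimension $\mu$ \cite{Gr}. It surjects onto $\widehat\Omega^{d+1}$, which has dimension $\tau$. Hence $\dim H^d(\widehat\Omega^*) = \mu - \tau$.
\item We have $\mu = \tau$ if and only if the singularity is \emph{quasi-homogeneous}, that is, $f$ is a weighted homogeneous polynomial with positive weights in suitable coordinates \cite{Sa}.
\end{enumerate}

\begin{theorem}\label{thm:hypersurface}
Suppose that $X_\Q$ has pure dimension $d \ge 1$ and only isolated hypersurface singularities.
\begin{enumerate}[(i)]
\item If all singularities are quasi-homogeneous, then $r_n = 0$ for all $n$.
\item In general, $r_{d+2} \ge \sum_x (\mu_x - \tau_x)$, where $x$ runs over the singular points of $X_{\overline\Q}$.
\end{enumerate}
Thus the torsion subgroups of all $NK_n(X)$ have finite exponent if and only if that of $NK_{d+2}(X)$ has, if and only if all singularities are quasi-homogeneous.
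\end{theorem}

\begin{proof}
The last statement follows from (i), (ii), (b) and Theorem \ref{thm:proper}.

For a separated $\Q$-scheme $U$ of finite type, write $V_*(U)$ for the groups defined in the introduction. They can be computed by \eqref{eq:generic} from any model of $U$ over $\Z$. The spectrum defining them satisfies Nisnevich descent and vanishes on smooth schemes. Therefore
\begin{equation}\label{eq:local}
V_*(X_\Q) = \bigoplus_x V_*(U_x),
\end{equation}
compatibly with $S$. Here $x$ runs over the singular points, and $U_x$ is any Nisnevich neighbourhood of $x$ with no other singular point.

(i): Let $k$ be a number field. Base change of a hyperresolution to the ring of integers of $k$ shows that $V_*(X_k) = V_*(X_\Q) \otimes k$. For suitable $k$, Artin approximation \cite[Corollary 2.6]{Ar} shows that each singular point of $X_k$ shares a Nisnevich neighbourhood with the vertex of a weighted homogeneous hypersurface $C$ over $k$ that is smooth away from its vertex. By \eqref{eq:local}, it suffices to show that $S = 0$ on $V_*(C)$.

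The grading defines a map $h: C \times \A^1 \to C$. At $t=1$ it is the identity, and at $t=0$ it factors through $\Spec k$. As $V_*(\Spec k) = 0$, the map $h^*$ embeds $V_*(C)$ into
$$NV_*(C) = \ker\big(V_*(C \times \A^1) \to V_*(C)\big).$$
Choose a hyperresolution of a model of $C$, with cofibre $D$. Its product with $\A^1$ is again a hyperresolution. By \eqref{eq:generic} and \eqref{eq:weights}, $NV_*(C)$ consists of the homotopy groups of the $\T$-orbits of $\bigoplus_m HH(D)_\Q \otimes (\T/C_m)_+$. The map $\T \to \T/C_m$ is a rational equivalence, so this $\T$-action is induced from the trivial subgroup. Hence $S = 0$ on $NV_*(C)$.

(ii): By \eqref{eq:local}, it suffices to treat $U = \Spec B$ with a single singular point $\m$. Let $k := B/\m$. We have to show that $S: V_{d+2}(U) \to V_d(U)$ has rank at least $[k:\Q](\mu-\tau)$.

Choose a hyperresolution of a model of $U$ as in Lemma \ref{lem:resolution}. Then $HH(G)_\Q$ is obtained by finite limits from the Hochschild homology of smooth $\Q$-schemes of dimension $\le d$. So its homotopy groups vanish in degrees $>d$, and the same holds for its homotopy fixed points. The map $\pi_{j+2} (HH(G)_\Q)^{t\T} \to \pi_j HC(G)_\Q$ is therefore bijective for $j \ge d$. Its source is the periodic cyclic homology $HP_{j+2}(B)$, by Proposition \ref{prop:descent} applied to $P_I$ with $I$ a point. The long exact sequence relating $V_*(U)$, $HC_*(B)$ and $\pi_*HC(G)_\Q$ now yields decompositions
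\begin{equation}\label{eq:split}
HC_j(B) = HP_{j+2}(B) \oplus V_j(U) \qquad (j \ge d),
\end{equation}
which are compatible with $S$.

There are natural maps
$$\Omega^d_B \xrightarrow{\ \varepsilon\ } HC_d(B) \longrightarrow \Omega^d_B/d\Omega^{d-1}_B$$
whose composite is the projection. Connes' operator $HC_d(B) \to HH_{d+1}(B)$ takes $\varepsilon(\omega)$ to the class of $d\omega$ \cite[\S 2.3]{Lo}. For $l \ge 1$, let
$$\rho_l: HC_d(B) \longrightarrow \Omega^d_{B/\m^l}/d\Omega^{d-1}_{B/\m^l}$$
be the induced map. The ring $B/\m^l$ contains a copy of $k$, and $HP_*(B/\m^l) = HP_*(k)$ by \cite{Go1}. Since $\Omega^d_k = 0$, naturality shows that $\rho_l$ vanishes on the summand $HP_{d+2}(B)$.

Let $\omega \in \Omega^d_B$ be closed. By Connes' sequence, $\varepsilon(\omega)$ lies in the image of $S$. By \eqref{eq:split}, it follows that $\rho_l(\varepsilon(\omega))$ lies in $\rho_l(S V_{d+2}(U))$. So the rank of $S$ is at least the dimension of the image of the closed forms in $\Omega^d_{B/\m^l}/d\Omega^{d-1}_{B/\m^l}$.

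Let $\widehat\Omega^*$ now be the $\m$-adic completion of $\Omega^*_B$. By (a), $H^d(\widehat\Omega^*)$ has dimension $[k:\Q](\mu-\tau)$ over $\Q$. The spaces $\Omega^j_{B/\m^l}$ are finite-dimensional, so
$$\widehat\Omega^d/d\widehat\Omega^{d-1} = \varprojlim_l \Omega^d_{B/\m^l}/d\Omega^{d-1}_{B/\m^l}.$$
Fix $l$ so large that $H^d(\widehat\Omega^*)$ injects into the $l$-th term and that $\m^{l-1}$ kills the finite length module $\Omega^{d+1}_B = \widehat\Omega^{d+1}$. Any closed form in $\widehat\Omega^d$ is congruent modulo $\m^l\widehat\Omega^d$ to some $\omega \in \Omega^d_B$. This $\omega$ is closed, because $d(\m^l \widehat\Omega^d) \subset \m^{l-1}\widehat\Omega^{d+1} = 0$. Thus the image of the closed forms contains $H^d(\widehat\Omega^*)$, which proves (ii).
\end{proof}

\end{document}
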